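\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lcm}{\operatorname{lcm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
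\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Boundedness of complements for Fano foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the boundedness of complements for foliations of arbitrary rank on projective varieties of Fano type, without assuming algebraic integrability. In particular, every lc Fano foliation $\Ff$ on a klt projective variety $X$ has an $n$-complement for some $n$ depending only on $\dim X$, so that $h^0(-nK_{\Ff})>0$. We also show that such an $X$ is always of Fano type.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\Cc$, and are normal and projective unless stated otherwise.

Shokurov's complements \cite{Sho00} are bounded on Fano type varieties. This is due to Birkar for hyperstandard coefficients \cite{Bir19}, and to Han, Liu, and Shokurov for DCC coefficients \cite{HLS19}. For foliations, Bertini's theorem and the usual vanishing theorems fail, and even the existence of a complement is not obvious. Liu, Meng, and Xie bounded local complements of foliated surfaces \cite{LMX23}. Addressing a problem of Cascini and Spicer, Chen, Jiao, and Voegtli \cite{CJV24} constructed $\Qq$-complements for algebraically integrable lc Fano foliations on klt varieties, and $1$-complements for those of rank one on surfaces. They left the boundedness of complements open. We prove it in every dimension and rank, and for foliations which need not be algebraically integrable.

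\begin{thm}\label{thm: fano}
For every positive integer $d$ there is a positive integer $n$ with the following property. Let $X$ be a klt variety of dimension $d$ and $\Ff$ an lc foliation on $X$ such that $-K_{\Ff}$ is ample. Then $X$ is of Fano type and $\Ff$ has an $n$-complement. In particular, $h^0(-nK_{\Ff})>0$.
\end{thm}

For algebraically integrable $\Ff$, the assertion that $X$ is of Fano type is a case of \cite[Theorem C]{C+25}, whose authors expected integrability to be unnecessary. We deduce the assertion from their theorem. The existence of the complement is a special case of the next result.

\begin{thm}\label{thm: complements}
For every positive integer $d$ and DCC set $\Phi\subset[0,1]$ there is a positive integer $n$ with the following property. Let $(X,\Ff,B)$ be a foliated triple of dimension $d$ such that $X$ is of Fano type and the coefficients of $B$ belong to $\Phi$. Assume that $(X,\Ff,B)$ has an $\Rr$-complement, or that it is lc and $-(K_{\Ff}+B)$ is nef. Then $(X,\Ff,B)$ has an $n$-complement, which may be chosen monotonic if $\overline{\Phi}\subset\Qq$.
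\end{thm}

The main step is to identify the complements of a foliation with the complements of one ordinary pair whose coefficients have bounded denominators.

\begin{thm}\label{thm: transfer}
For every positive integer $d$ there is a positive integer $I$ with the following property. Let $\Ff$ be a foliation on a Fano type variety $X$ of dimension $d$. Assume that $(X,\Ff,B_0)$ is lc and $K_{\Ff}+B_0\sim_{\Rr}0$ for some $B_0\geq0$. Then there is a boundary $\Gamma$ on $X$ such that:
\begin{enumerate}
\item $I\Gamma$ is integral and $I(K_X+\Gamma)\sim IK_{\Ff}$.
\item For any $\Rr$-divisor $B\geq 0$ with $K_{\Ff}+B\sim_{\Rr}0$, the triple $(X,\Ff,B)$ is lc if and only if the pair $(X,B+\Gamma)$ is lc. In this case $B$ and $\Gamma$ have no common component.
\end{enumerate}
\end{thm}

We also obtain an index theorem for log Calabi--Yau foliations.

\begin{cor}\label{cor: index}
Let $(X,\Ff,B)$ be an lc foliated triple such that $X$ is of Fano type, $K_{\Ff}+B\equiv0$, and the coefficients of $B$ lie in a finite set $\Phi\subset[0,1]\cap\Qq$. Then $n(K_{\Ff}+B)\sim0$ for some positive integer $n$ depending only on $\dim X$ and $\Phi$.
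\end{cor}

To prove Theorem \ref{thm: transfer} we treat the algebraic and transcendental parts of $\Ff$ separately. In Section 3 we show that the space of leaves of the algebraic part has a canonical orbifold structure of Fano type. The divisor $\Gamma$ comes from a bounded complement of this orbifold. In Section 4 we bound the index of the transcendental part. Related work includes the structure theory of foliations with nef or trivial anti-canonical class (cf. \cite{AD13,Dru17,LPT18,Ou21}) and the boundedness of adjoint foliated structures \cite{C+25}.

\section{Preliminaries}

Our conventions for pairs and the minimal model program are those of \cite{KM98,BCHM10}.

\begin{defn}
A \emph{foliation} $\Ff$ on $X$ is a saturated subsheaf $T_{\Ff}\subset T_X$ closed under the Lie bracket. We allow $T_{\Ff}=0$ and $T_{\Ff}=T_X$. It is determined by its generic stalk, so it induces a foliation on every birational model. Its canonical class is given by $\Oo_X(-K_{\Ff})=\det T_{\Ff}$. For a prime divisor $E$ over $X$, let $\epsilon_{\Ff}(E)=0$ if $E$ is invariant and $\epsilon_{\Ff}(E)=1$ otherwise.

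A \emph{foliated triple} $(X,\Ff,B)$ consists of $X$, $\Ff$, and an $\Rr$-divisor $B\geq0$ such that $K_{\Ff}+B$ is $\Rr$-Cartier. If $\mu\colon Y\to X$ is birational and $E$ is a prime divisor on $Y$, its \emph{log discrepancy} is
$$a(E,\Ff,B):=\mult_E\big(K_{\Ff_Y}-\mu^*(K_{\Ff}+B)\big)+\epsilon_{\Ff}(E).$$
The triple is \emph{lc} if these numbers are all non-negative. For $T_{\Ff}=T_X$ we get the usual log discrepancy $a(E,X,B)$.

Let $(X,\Ff,B^+)$ be lc. It is an \emph{$\Rr$-complement} of $(X,\Ff,B)$ if $B^+\geq B$ and $K_{\Ff}+B^+\sim_{\Rr}0$. It is an \emph{$n$-complement} if $n(K_{\Ff}+B^+)\sim0$ and $nB^+\geq n\lfloor B\rfloor+\lfloor(n+1)\{B\}\rfloor$. An $n$-complement is \emph{monotonic} if $B^+\geq B$.
\end{defn}

\begin{thm}[{\cite[Theorem 1.7]{Bir19}, \cite[Theorem 1.8]{HLS19}}]\label{thm: classical}
Let $d,p$ be positive integers and $\Phi\subset[0,1]$ a DCC set. There is a positive integer $n$ divisible by $p$ with the following property. If $X$ is of Fano type of dimension $d$ and $(X,B)$ is a pair with coefficients in $\Phi$ which has an $\Rr$-complement, then $(X,B)$ has an $n$-complement. It may be chosen monotonic if $\overline\Phi\subset\Qq$.
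\end{thm}

\begin{thm}[{\cite[Theorem C]{C+25}}]\label{thm: ai fano}
If a klt variety $X$ carries an algebraically integrable lc foliation $\Gg$ with $-K_{\Gg}$ ample, then $X$ is of Fano type.
\end{thm}

A foliation is \emph{purely transcendental} if no positive-dimensional algebraic subvariety through a very general point is tangent to it.

\begin{thm}[{\cite[Theorem 1.1]{CP19}, \cite{BM16}}]\label{thm: cp}
Let $\Hh$ be a purely transcendental foliation on a smooth variety. Then every subsheaf of $T_{\Hh}$ has non-positive degree on every movable curve class. In particular, $K_{\Hh}$ is pseudo-effective by \cite{BDPP13}.
\end{thm}

We write $S^{[j]}\Ee$ for the reflexive symmetric power of a reflexive sheaf $\Ee$. Fix an ample Cartier divisor $A$. The sheaf $\Ee$ is \emph{pseudo-effective} if for every integer $a>0$ there is $b>0$ such that $S^{[ab]}\Ee(bA)$ is generated by global sections at the generic point. This does not depend on $A$.

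\begin{thm}[\cite{Mat23}, see also \cite{HP19,MZ26}]\label{thm: flat}
Let $\Ee$ be a pseudo-effective reflexive sheaf on a klt variety $W$ with $c_1(\Ee)\equiv 0$. Then there is a finite Galois quasi-\'etale cover of $W$ on which the reflexive pullback of $\Ee$ is a numerically flat vector bundle.
\end{thm}

\subsection{Forms along a foliation}
Let $\Ff$ have rank $r$. A \emph{form along $\Ff$} is a non-zero element of the generic stalk of $\wedge^rT_{\Ff}^*$. A \emph{$\Qq$-form} is a formal root $\theta=\sigma^{1/m}$, where $\sigma$ is a non-zero element of the $m$-th tensor power of this line. In this case we say that $\theta^m$ is rational. A $\Qq$-form defines a $\Qq$-divisor $\dv_Y\theta\sim_{\Qq}K_{\Ff_Y}$ on every model $Y$. We put
$$\ell_E(\theta):=\ord_E\theta+\epsilon_{\Ff}(E).$$
If $B$ is a $\Qq$-divisor and $K_{\Ff}+B\sim_{\Qq}0$, then $\dv_X\theta=-B$ for some $\Qq$-form $\theta$, and $a(E,\Ff,B)=\ell_E(\theta)$ for all $E$. Forms along $T_X$ are called \emph{volume forms}.

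Let $\pi\colon X\dashrightarrow Z$ be a dominant rational map, and put $K=\Cc(X)$ and $L=\Cc(Z)$. A prime divisor $E$ over $X$ is \emph{horizontal} if $\ord_E$ is trivial on $L$. Otherwise it is \emph{vertical}, and $\ord_E|_L=m_E\ord_{D_E}$ for a positive integer $m_E$ and a prime divisor $D_E$ over $Z$. We then say that $E$ \emph{lies over} $D_E$.

\begin{lem}\label{lem: additive}
Let $\Gg$ be the foliation $\Der(K/L)$, let $\Hh$ be a foliation on $Z$, and let $\Ff=\pi^{-1}\Hh$. If $\theta$ and $\eta$ are $\Qq$-forms along $\Gg$ and $\Hh$, then $\theta\eta$ is a $\Qq$-form along $\Ff$, and:
\begin{enumerate}
\item If $E$ is horizontal, then $\epsilon_{\Gg}(E)=\epsilon_{\Ff}(E)=1$ and $\ell_E(\theta\eta)=\ell_E(\theta)$.
\item If $E$ is vertical, then $\epsilon_{\Gg}(E)=0$, $\epsilon_{\Ff}(E)=\epsilon_{\Hh}(D_E)$, and $\ell_E(\theta\eta)=\ell_E(\theta)+m_E\ell_{D_E}(\eta)$.
\end{enumerate}
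\end{lem}
\begin{proof}
The product is defined by the sequence $0\to T_{\Gg}\to T_{\Ff}\to K\otimes_LT_{\Hh}\to0$ of generic stalks. Let $\Oo_E$ be the valuation ring of $E$, and let
$$\Lambda_E:=\{\delta\in\Der K\mid \delta f/f\in\Oo_E\text{ for all }f\in K^*\}.$$
The dual of $\Lambda_E$ has a basis $d\log t,d\log u_1,d\log u_2,\dots$, where $t$ is a uniformizer and the $u_i$ are units whose residues form a transcendence basis. The lattice $T_{\Ff}\cap\Lambda_E$ equals the stalk of $T_{\Ff}$ at $E$ if $E$ is invariant, and has colength one in it otherwise. Therefore, for a form $\sigma$ along $\Ff$,
\begin{equation}\label{eq: lattice}
\ell_E(\sigma)=\ord_E\sigma(\delta_1\wedge\dots\wedge\delta_r),\qquad \delta_1,\dots,\delta_r\text{ a basis of }T_{\Ff}\cap\Lambda_E.
\end{equation}
Also, $E$ is non-invariant exactly when the reduction of $T_{\Ff}\cap\Lambda_E$ modulo $t$ contains the Euler element $e_E\colon d\log f\mapsto\ord_Ef$.

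Put $\Lambda=\Lambda_{D_E}$ if $E$ is vertical and $\Lambda=\Der L$ if $E$ is horizontal. A basis of $\Lambda^*$ made of logarithmic differentials as above extends to a basis of $\Lambda_E^*$, since we are in characteristic zero. Hence the restriction $\Lambda_E\to\Oo_E\otimes\Lambda$ is surjective. Its kernel is $T_{\Gg}\cap\Lambda_E$, and the preimage of $\Oo_E\otimes(T_{\Hh}\cap\Lambda)$ is $T_{\Ff}\cap\Lambda_E$. It sends $e_E$ to $m_Ee_{D_E}$ in the vertical case and to $0$ in the horizontal case. All assertions follow.
\end{proof}

\begin{setup}\label{setup}
Let $X$ be $\Qq$-factorial of dimension $d$, and let $\Ff$ be a foliation on $X$. There are a dominant map $\pi\colon X\dashrightarrow Z$, with $L=\Cc(Z)$ algebraically closed in $K=\Cc(X)$, and a purely transcendental foliation $\Hh$ on $Z$ such that $\Ff=\pi^{-1}\Hh$ \cite[Section 2]{LPT18}. The foliation $\Gg=\Der(K/L)$ is the \emph{algebraic part} of $\Ff$. We call $(X,\Ff,B)$ \emph{generically lc} if $a(E,\Ff,B)\geq0$ for all horizontal $E$.

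A prime divisor over $Z$ is \emph{visible} if some prime divisor on $X$ lies over it, and \emph{invisible} otherwise. On any model of $Z$, only finitely many prime divisors are invisible, and only finitely many visible divisors are exceptional over that model. We always take $Z$ smooth and such that all visible divisors appear on it. This property passes to higher smooth models.

Let $Y$ be a smooth variety with a birational morphism $\mu\colon Y\to X$ such that $f=\pi\circ\mu$ is a morphism. For a $\Qq$-divisor $N$ on $Z$ we put
$$\pi^*N:=\mu_*f^*N=\sum_Pm_P(\ord_{D_P}N)P,$$
where $P$ runs over the vertical prime divisors on $X$. Thus $\pi^*N=0$ if and only if $N$ is supported on invisible divisors, and then $f^*N$ is $\mu$-exceptional. By Lemma \ref{lem: additive},
\begin{equation}\label{eq: ramification}
\dv_X(\theta\eta)=\dv_X\theta+\pi^*\dv_Z\eta+R,\qquad R:=\sum_P(m_P-1)\epsilon_{\Hh}(D_P)P\geq0.
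\end{equation}
\end{setup}

\begin{lem}\label{lem: bertini}
In Set-up \ref{setup}, let $(X,\Ff,B)$ be generically lc.
\begin{enumerate}
\item If $K_{\Ff}+B\sim_{\Rr}0$, then $B$ is a convex combination of $\Qq$-divisors $B_i\geq0$ such that $K_{\Ff}+B_i\sim_{\Qq}0$ and $(X,\Ff,B_i)$ is generically lc.
\item If $-(K_{\Ff}+B)$ is semi-ample, then there is $B^+\geq B$ such that $K_{\Ff}+B^+\sim_{\Rr}0$ and $(X,\Ff,B^+)$ is generically lc.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\mu$ to be a log resolution of $(X,B)$, and write $K_{\Ff_Y}+B_Y=\mu^*(K_{\Ff}+B)$. Let $\theta,\eta$ be forms along $\Gg,\Hh$, and let $\omega$ be a volume form on $Z$. By Lemma \ref{lem: additive}(1), the divisors of $\theta\eta$ and $\theta\omega$ have the same horizontal part on every model. Hence $a(E,\Ff,B)=a(E,Y,B_Y)$ for all horizontal $E$. So being generically lc means that the horizontal coefficients of $B_Y$ are at most $1$. These are finitely many rational affine inequalities in the coefficients of $B$, which gives (1). Bertini's theorem on $Y$ gives (2).
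\end{proof}

\section{The algebraic part}

We keep Set-up \ref{setup} throughout this section. Let $V$ be the normalization of the generic fiber of the graph of $\pi$ over $Z$. It is a projective variety over $L$ with function field $K$, and it is finite over $X\times_{\Cc}L$. Its prime divisors are the horizontal prime divisors on $X$ together with finitely many horizontal divisors which are exceptional over $X$.

\subsection{The canonical bundle formula}
The first lemma is a valuative form of a known property of log leaves (cf. \cite{AD13,Dru17}).

\begin{lem}\label{lem: dicritical}
If a prime divisor $E$ on $V$ is exceptional over $X$, then $a(E,\Gg,0)\leq0$.
\end{lem}
\begin{proof}
Let $r=\rk\Gg$, and let $\mathfrak o$ be the local ring of $X$ at the center of $E$. The residue field $\kappa(E)$ has transcendence degree $r-1$ over $L$. It is algebraic over the field generated by $L$ and $\kappa(\mathfrak o)$, because $V\to X\times_{\Cc}L$ is finite. Choose $f_1,\dots,f_{r-1}\in\mathfrak o$ whose residues are algebraically independent over $L$.

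Passing to the local index one cover of $K_{\Gg}$ multiplies $a(E,\Gg,0)$ by a positive integer, by Lemma \ref{lem: additive}. It preserves the exceptionality of $E$ and the property of the $f_i$. So we may assume that $\det T_{\Gg}$ has a generator $\xi$ over $\mathfrak o$. Suppose that the integer $a:=a(E,\Gg,0)$ is positive.

The derivation $\delta(g):=\xi(df_1\wedge\dots\wedge df_{r-1}\wedge dg)$ preserves $\mathfrak o$, since $\mathfrak o$ is normal. It kills $L(f_1,\dots,f_{r-1})$. Let $t$ be a uniformizer at $E$. Then $d\log f_1,\dots,d\log f_{r-1},d\log t$ form a basis of the dual of $T_{\Gg}\cap\Lambda_E$, so $\ord_E(\delta t/t)=-a$ by \eqref{eq: lattice}. Moreover $(t/\delta t)\delta\in\Lambda_E$ reduces to $e_E$. Thus, for $g\in K^*$,
$$\delta g/g\equiv(\ord_Eg)\,\delta t/t\pmod{t^{1-a}\Oo_E}.$$
So $\delta$ lowers every non-zero order by exactly $a$. Since $\delta(\mathfrak o)\subset\mathfrak o$, the order of every non-zero element of $\mathfrak o$ is a multiple of $a$.

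If $g,h\in\mathfrak o$ both have order $ja$, the congruence shows that $g/h$ and $\delta^jg/\delta^jh$ have the same residue. Here $\delta^jh$ is a unit of $\mathfrak o$. Hence $\kappa(E)=\kappa(\mathfrak o)$, so the center of $E$ is a divisor. This is a contradiction.
\end{proof}

\begin{lem}\label{lem: cbf}
Let $\theta$ be a $\Qq$-form along $\Gg$ such that $\ell_E(\theta)\geq0$ for all horizontal $E$, and $\ell_E(\theta)\leq1$ for all prime divisors $E$ on $V$. After replacing $Z$ by a higher model, there is a nef $\Qq$-divisor $M$ on $Z$ such that, for every prime divisor $D$ over $Z$,
$$\ord_DM=\min\{\ell_E(\theta)/m_E\mid E\text{ lies over }D\}.$$
\end{lem}
\begin{proof}
Let $\omega$ be a volume form on $Z$, and put $K_Z=\dv_Z\omega$ and $B_Y=-\dv_Y(\theta\omega)$. Then $K_Y+B_Y\sim_{\Qq}0$. The generic fiber of $(Y,B_Y)\to Z$ is crepant to an lc pair on $V$ with effective boundary, and $H^0(V,\Oo_V)=L$. So $(Y,B_Y)\to Z$ is an lc-trivial fibration. Its moduli b-divisor therefore descends to a nef $\Qq$-divisor $M$ on a sufficiently high model (\cite[Theorem 3.6]{FG14}, \cite{Amb04,Kol07}).

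We normalize the moduli part by $K_Z+B_Z+M=0$, where $B_Z$ is the discriminant. The lc threshold over the generic point of $D$ is
$$\min_E\ell_E(\theta\omega)/m_E=\ord_D\omega+1+\min_E\ell_E(\theta)/m_E.$$
The coefficient of $D$ in $B_Z$ is $1$ minus this number, which gives the formula.
\end{proof}

\begin{lem}\label{lem: psef}
Let $N$ be a pseudo-effective $\Qq$-divisor on $Z$.
\begin{enumerate}
\item $\ord_E(\pi^*N)\geq0$ for every horizontal $E$.
\item If $\pi^*N=0$, then $N\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The linear function $N\mapsto\ord_E(\pi^*N)$ vanishes on principal divisors and is non-negative on effective divisors. Apply it to $N+sA$ with $A$ ample, and let $s\to0^+$.

(2) Let $A$ be ample on $Y$. For rational $s>0$ choose $0\leq C_s\sim_{\Qq}f^*N+sA$. Since $\mu_*f^*N=0$,
$$f^*N=C_s-\mu^*\mu_*C_s+s(\mu^*\mu_*A-A).$$
The effective divisors $\frac1s\mu^*\mu_*C_s$ have a fixed numerical class, so their coefficients are bounded. Letting $s\to0^+$ gives $f^*N\geq0$.
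\end{proof}

For algebraically integrable $\Ff$, part (1) of the next proposition is close to \cite[Section 5]{CJV24}. Comparing $K_{\Ff}$ with $K_{\Gg}$ by positivity is an idea of Druel \cite{Dru17}; see also \cite{Ou21}.

\begin{prop}\label{prop: rigidity}
Let $B\geq0$ be a $\Qq$-divisor such that $K_{\Ff}+B\sim_{\Qq}0$ and $(X,\Ff,B)$ is generically lc. Then:
\begin{enumerate}
\item $(X,\Ff,B)$ is lc, every component of $B$ is horizontal, and $R=0$.
\item $K_{\Gg}\equiv K_{\Ff}$ and $(X,\Gg,B)$ is lc.
\item If $X$ is rationally connected, then $K_{\Gg}\sim_{\Qq}K_{\Ff}$, and there is a $\Qq$-form $\eta$ along $\Hh$ with $\ord_D\eta=0$ for all visible $D$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a form $\eta_0$ along $\Hh$ and a $\Qq$-form $\theta$ along $\Gg$ with $\dv_X(\theta\eta_0)=-B$. Put $K_{\Hh}=\dv_Z\eta_0$. It is pseudo-effective on every smooth model of $Z$ by Theorem \ref{thm: cp}. By \eqref{eq: ramification},
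\begin{equation}\label{eq: divtheta}
\dv_X\theta=-B-R-\pi^*K_{\Hh}.
\end{equation}
For horizontal $E$ we have $\ell_E(\theta)=a(E,\Ff,B)\geq0$. This number is at most $1$ if $E$ is a divisor on $X$. If $E$ is a divisor on $V$ which is exceptional over $X$, then Lemmas \ref{lem: dicritical} and \ref{lem: psef}(1) give
$$\ell_E(\theta)=a(E,\Gg,0)-\ord_E(B+R+\pi^*K_{\Hh})\leq0.$$
So Lemma \ref{lem: cbf} applies to $\theta$ and gives a nef divisor $M$.

By the formula for $M$, the vertical part of $\dv_X\theta$ is $\pi^*M+Q$ with $Q\geq0$. If $B^v$ is the vertical part of $B$, then \eqref{eq: divtheta} gives
$$\pi^*K_{\Hh}+\pi^*M+B^v+R+Q=0.$$
Let $A$ be ample on $X$. Each of the five terms has non-negative intersection with $A^{d-1}$, so all five intersection numbers vanish. Hence $B^v=R=Q=0$ and $\pi^*(K_{\Hh}+M)=0$. Also $f^*M\cdot(\mu^*A)^{d-1}=0$. As $f^*M$ is nef and $\mu^*A$ is nef and big, this forces $f^*M\equiv0$, and so $M\equiv 0$.

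By Lemma \ref{lem: psef}(2), $K_{\Hh}+M\geq0$ on $Z$ and on every higher smooth model. Thus, for vertical $E$ and $D=D_E$,
$$a(E,\Ff,B)=\ell_E(\theta)+m_E\ell_D(\eta_0)\geq m_E(\ord_DM+\ord_D\eta_0)\geq0.$$
This proves (1).

Equation \eqref{eq: divtheta} now reads $\dv_X\theta+B=\pi^*M$. The negativity lemma gives $\mu^*\pi^*M=f^*M\equiv0$. Hence $K_{\Gg}+B\equiv0$, and $a(E,\Gg,B)=\ell_E(\theta)-\ord_E(f^*M)\geq0$ for every $E$. This proves (2).

If $X$ is rationally connected, so is $Z$. Then $M=\dv_Zg$ for some $g\in L^*\otimes\Qq$, and (3) holds with $\eta=g\eta_0$.
\end{proof}

\subsection{The space of leaves}
For a visible divisor $D$, let $m(D)$ be the largest value of $m_P$ among the prime divisors $P$ on $X$ lying over $D$. It equals $1$ for all but finitely many $D$. When $\pi$ is a morphism, arguments like the one below go back to Ambro \cite{Amb05}. The new point is that the form defining a foliated complement can be used to remove the negative coefficients caused by the indeterminacy of $\pi$.

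\begin{prop}\label{prop: leaves}
Assume that $X$ is of Fano type, that $\dim Z>0$, and that there is a divisor $B$ as in Proposition \ref{prop: rigidity}. Then $Z$ has a $\Qq$-factorial model $W$ of Fano type whose prime divisors are exactly the visible divisors. Moreover, the pair $(W,\Delta_W)$ has an $\Rr$-complement, where
$$\Delta_W:=\sum_D\Big(1-\frac1{m(D)}\Big)D.$$
\end{prop}
\begin{proof}
The variety $X$ is rationally connected \cite{Zha06}. By Proposition \ref{prop: rigidity} there is a $\Qq$-form $\theta$ along $\Gg$ with $\dv_X\theta=-B$ and $\ell_E(\theta)\geq0$ for all $E$. Also $\ell_P(\theta)=0$ for every vertical prime divisor $P$ on $X$.

Fix an effective ample divisor $A$ on $Z$. On higher models we write $A$ for its pullback. Since $X$ is of Fano type, there are a rational number $c>0$ and a $\Qq$-divisor $\Delta\geq c\pi^*A$ such that $(X,\Delta)$ is klt and $K_X+\Delta\sim_{\Qq}0$. Choose a volume $\Qq$-form $\Theta$ on $X$ with $\dv_X\Theta=-\Delta$, and a volume form $\omega$ on $Z$. For rational $t\in(0,1)$ consider the $\Qq$-form
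$$\theta_t:=\theta^{1-t}(\Theta/\omega)^t$$
along $\Gg$. For horizontal $E$ we have $\ell_E(\theta_t)=(1-t)\ell_E(\theta)+t\ell_E(\Theta)>0$. This is at most $1$ if $E$ is a divisor on $X$. For the finitely many other prime divisors on $V$, Lemma \ref{lem: dicritical} gives $\ell_E(\theta)=a(E,\Gg,B)\leq0$. So Lemma \ref{lem: cbf} applies to $\theta_t$ for $t$ small. Fix such a $t$, and let $M$ be the resulting nef divisor.

For a prime divisor $D$ over $Z$, put
$$\alpha(D):=\ell_D(\omega)+\frac1t\ord_DM=\min_{E\text{ over }D}\frac{\ell_E(\Theta)+\frac{1-t}t\ell_E(\theta)}{m_E}>0.$$
The divisor $B_Z:=\sum_D(1-\alpha(D))D$ on $Z$ satisfies $K_Z+B_Z+M/t\sim_{\Qq}0$. If $D$ is visible, take $E$ to be a prime divisor on $X$ over $D$ with $m_E=m(D)$. This gives
\begin{equation}\label{eq: visible}
1-\alpha(D)\geq1-\frac1{m(D)}+c\ord_DA.
\end{equation}
Passing to a higher model, we may assume that $B_Z$ and the invisible divisors on $Z$ together have simple normal crossing support.

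Let $B'$ be obtained from $B_Z$ by giving every invisible divisor on $Z$ the coefficient $1-\delta$, for a small rational $\delta>0$. Then $(Z,B')$ is klt, and $N:=B'-B_Z\geq0$ has as its support the union of the invisible divisors on $Z$. Let $\Delta_Z:=\sum_{D\text{ visible}}(1-1/m(D))D$. By \eqref{eq: visible}, $B'-\Delta_Z$ is at least a positive multiple of $A$. Hence $B'-\Delta_Z\sim_{\Qq}A_1+E_1$ with $A_1$ ample and $E_1\geq0$. For small rational $s>0$ and a general effective $A_2\sim_{\Qq}sA_1+M/t$, put
$$B'':=\Delta_Z+(1-s)(B'-\Delta_Z)+sE_1+A_2.$$
Then $(Z,B'')$ is klt, $B''$ is big, $B''\geq\Delta_Z$, and $K_Z+B''\sim_{\Qq}N$.

By \cite{BCHM10}, some $(K_Z+B'')$-MMP ends with a $\Qq$-factorial good minimal model $W$. It contracts only components of $N$. Since $f^*N$ is $\mu$-exceptional, $\kappa(N)=0$. The pushforward of $N$ to $W$ is effective, semi-ample, and of Iitaka dimension zero, so it vanishes. Thus the prime divisors on $W$ are exactly the visible ones. Finally, $(W,B''_W)$ is klt, $K_W+B''_W\sim_{\Qq}0$, and $B_W''\geq\Delta_W$ is big. So $W$ is of Fano type and $B''_W$ is the required complement.
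\end{proof}

\section{The transcendental part}

The purpose of this section is the index bound in Proposition \ref{prop: index}. We follow the pattern of \cite{Dru18,HP19}: transcendence of the leaves gives positivity of a cotangent sheaf, and positivity gives flatness. To use Theorem \ref{thm: flat} we need generic generation, and not just non-zero sections. For this we iterate the auxiliary polynomial argument familiar from \cite{Bos01,BM16}.

\subsection{Interpolation along a leaf}
Let $P=\Cc[z_1,\dots,z_N]$, and let $\widehat P$ be its completion at the origin, with maximal ideal $\mm$. Write $P_{\leq s}$ for the polynomials of degree at most $s$. We call an ideal $J\subset\widehat P$ \emph{transcendental} if
$$\dim P/(\mathfrak p\cap P)>\dim\widehat P/\mathfrak p$$
for every prime $\mathfrak p\supset J$ other than $\mm$. Equivalently, the formal germ defined by $J$ contains no branch of a positive-dimensional algebraic variety.

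\begin{lem}\label{lem: interpolation}
Let $J$ be transcendental and $\tau>0$. Then there is $c\geq0$ such that $P_{\leq\tau k+c}\to\widehat P/(J+\mm^k)$ is surjective for every $k\geq0$.
\end{lem}
\begin{proof}
Any ideal containing $J$ is transcendental. By Noetherian induction we may assume the lemma for all strictly larger ideals. The statement is clear if $\widehat P/J$ has finite length, so let $e:=\dim\widehat P/J>0$.

The image of $P_{\leq m}$ in $\widehat P/J$ has dimension at least a positive constant times $m^{e+1}$. On the other hand, $\dim_{\Cc}\widehat P/(J+\mm^l)=O(l^e)$. So for some $m>0$ and $l:=\lceil m/\tau\rceil$ there is a polynomial $h\in P_{\leq m}$ with $h\notin J$ and $h\in J+\mm^l$. Let $c$ be a constant which works for $J+(h)$. We show by induction on $k$ that it works for $J$.

Given $g\in\widehat P$, write $g\equiv p+hg'$ modulo $J+\mm^k$, with $\deg p\leq\tau k+c$. If $k\leq l$, then $g\equiv p$. Otherwise $g'\equiv p'$ modulo $J+\mm^{k-l}$, with $\deg p'\leq\tau(k-l)+c$. Then $g\equiv p+hp'$ modulo $J+\mm^k$, and $\deg(hp')\leq m+\tau(k-l)+c\leq\tau k+c$.
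\end{proof}

\begin{lem}\label{lem: cotangent}
Let $\Hh$ be a purely transcendental foliation of rank $r>0$ on a variety $W$, with $K_{\Hh}\sim_{\Qq}0$. Then $\Ee:=T_{\Hh}^*$ is pseudo-effective.
\end{lem}
\begin{proof}
Let $e=\dim W$. Applying Theorem \ref{thm: cp} on a resolution, we see that $\Ee$ is slope semistable of degree zero for any polarization. By \cite{Fle84} we may choose a very ample divisor $A$ such that $\Ee$ is semistable on a general complete intersection curve of members of $|A|$. We may also assume that $T_{\Hh}(A)$ is globally generated. We work on the open set where $W$ is smooth and $\Hh$ is regular. Its complement has codimension at least two, so this does not change sections of reflexive sheaves.

Let $s_j=\binom{j+r-1}{r-1}$ be the rank of $S^j\Ee$. Let $\rho(j,t)$ be the rank of the subsheaf of $S^j\Ee(tA)$ generated by global sections.

\medskip
\noindent\textbf{Step 1}. We claim that
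\begin{equation}\label{eq: upper}
h^0(S^j\Ee(tA))\leq\rho(j,t)\,p(t),
\end{equation}
where $p(t)$ is the number of $\nu\in\mathbb Z_{\geq0}^e$ with $\nu_1+\dots+\nu_{e-1}+\nu_e/A^e\leq t$. Note that $p(t)=A^et^e/e!+O(t^{e-1})$.

Choose a general flag $W\supset W_1\supset\dots\supset W_{e-1}=C\ni x$, where $W_i$ is an intersection of $i$ members of $|A|$. Given a non-zero section, let $\nu_1$ be its order along $W_1$. Divide by the $\nu_1$-th power of the equation of $W_1$, restrict to $W_1$, and continue. We arrive at a non-zero section of $S^j\Ee\big((t-\nu_1-\dots-\nu_{e-1})A\big)|_C$, with some order $\nu_e$ at $x$.

The bundle $S^j\Ee|_C$ is semistable of degree zero, so $\nu_e\leq(t-\nu_1-\dots-\nu_{e-1})A^e$. The leading coefficient at $x$ lies in a fixed space of dimension $\rho(j,t)$, because the subsheaf generated by global sections is a subbundle near $x$. Filtering the space of sections lexicographically by $\nu$ proves \eqref{eq: upper}.

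\medskip
\noindent\textbf{Step 2}. Let $\mathcal J^k_m$ be the bundle of $k$-jets of sections of $\Oo(mA)$ along the leaves of $\Hh$. It has a filtration with graded pieces $S^j\Ee(mA)$ for $0\leq j\leq k$. Embed $W$ by $|A|$. In affine coordinates centered at a very general point, the ideal of the formal leaf through that point is transcendental. By Lemma \ref{lem: interpolation}, there are integers $m=m(k)=o(k)$ such that $\mathcal J^k_m$ is generically generated by global sections. It therefore contains a trivial subsheaf of full rank.

Fix $\tau\in(0,\frac14)$, let $t=\lceil\tau k\rceil$, and let $k\to\infty$. By \eqref{eq: upper},
$$h^0((t-m)A)\sum_{j\leq k}s_j\leq h^0\big(\mathcal J^k_m((t-m)A)\big)\leq p(t)\sum_{j\leq k}\rho(j,t).$$
Since $h^0((t-m)A)/p(t)\to1$, we get $\sum_{j\leq k}(s_j-\rho(j,t))=o(k^r)$. On the other hand, $s_t\geq(\tau k)^{r-1}/(r-1)!$. So for large $k$ there is $j\in[k/2,k]$ with
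\begin{equation}\label{eq: defect}
s_j-\rho(j,t)<s_t.
\end{equation}

\medskip
\noindent\textbf{Step 3}. At the generic point, let $U\subset S^j\Ee$ be the span of the global sections of $S^j\Ee(tA)$. We claim that the contraction $S^tT_{\Hh}\otimes U\to S^{j-t}\Ee$ is surjective. Otherwise a non-zero $u\in S^{j-t}T_{\Hh}$ annihilates its image. Then the $s_t$-dimensional space $u\cdot S^tT_{\Hh}$ annihilates $U$, contradicting \eqref{eq: defect}.

As $T_{\Hh}(A)$ is globally generated, $S^{[j-t]}\Ee(2tA)$ is generically generated. Given $a>0$, we may take $\tau$ so small and $k$ so large that $b:=j-t\geq2at$. Taking $a$-th powers of sections shows that $S^{[ab]}\Ee(2atA)$, and hence $S^{[ab]}\Ee(bA)$, is generically generated.
\end{proof}

\subsection{The index}
Let $\varphi$ be Euler's function, and put $I_0(d):=\lcm\{k\mid\varphi(k)\leq d\}$.

\begin{prop}\label{prop: index}
Let $W$ be a $\Qq$-factorial Fano type variety of dimension at most $d$. Let $\Hh$ be a purely transcendental foliation on $W$ with $K_{\Hh}\sim_{\Qq}0$. Then $I_0(d)K_{\Hh}\sim0$.
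\end{prop}
\begin{proof}
We may assume that $\rk\Hh>0$. By Lemma \ref{lem: cotangent} and Theorem \ref{thm: flat}, there is a Galois quasi-\'etale cover $W'\to W$ such that the tangent sheaf of the induced foliation $\Hh'$ is a numerically flat vector bundle. The variety $W'$ is of Fano type. A resolution of it is rationally connected, hence simply connected with $H^1(\Oo)=0$. On this resolution a numerically flat bundle is an iterated extension of unitary flat bundles \cite{DPS94}, and so is trivial. Therefore
$$T_{\Hh'}=\hh\otimes\Oo_{W'},\qquad\hh:=H^0(W',T_{\Hh'}).$$

The space $\hh$ is a Lie subalgebra of the Lie algebra of the linear algebraic group $\operatorname{Aut}^0(W')$. It contains no non-zero algebraic Lie subalgebra, because the orbits of the corresponding group would be algebraic subvarieties tangent to $\Hh'$. By Chevalley's theorem \cite[Corollary 7.9]{Bor91}, $[\hh,\hh]$ is algebraic, so $\hh$ is commutative.

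Hence the smallest algebraic subgroup whose Lie algebra contains $\hh$ is a product $T\times U$ of a torus and a vector group. We have $\dim T\leq d$, since $T$ acts faithfully on $W'$. Every line in $\Lie U$ is algebraic, so $\hh\cap\Lie U=0$. Thus $\hh$ embeds in $\Lie T$, equivariantly for the Galois group of $W'\to W$.

The Galois group acts on $\Lie T$ through integer matrices of size at most $d$. So its eigenvalues on $\hh$ are roots of unity whose orders $k$ satisfy $\varphi(k)\leq d$. It follows that a generator of $(\det\hh)^{\otimes I_0(d)}$ is Galois invariant. It descends to a trivialization of $\Oo_W(-I_0(d)K_{\Hh})$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: transfer}]
Passing to a small $\Qq$-factorialization, we may assume that we are in Set-up \ref{setup}. By Lemma \ref{lem: bertini}(1) we may assume that $B_0$ is a $\Qq$-divisor. If $Z$ is a point, then $T_{\Ff}=T_X$ and we take $\Gamma=0$. Otherwise, let $(W,\Delta_W)$ be given by Proposition \ref{prop: leaves}.

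By Proposition \ref{prop: rigidity}(3), $K_{\Hh}\sim_{\Qq}0$ on $W$. The coefficients of $\Delta_W$ belong to $\{1-\frac1m\mid m\in\mathbb Z_{>0}\}$. So Theorem \ref{thm: classical} and Proposition \ref{prop: index} give an integer $I$, depending only on $d$, such that $(W,\Delta_W)$ has a monotonic $I$-complement $\Delta_W^+$ and $IK_{\Hh}\sim0$ on $W$. Choose a volume $\Qq$-form $\omega$ on $W$ and a $\Qq$-form $\eta$ along $\Hh$ such that $\omega^I$ and $\eta^I$ are rational and
$$\dv_W\omega=-\Delta_W^+,\qquad\dv_W\eta=0.$$
Then $\ell_D(\omega)\geq0$ for all $D$, and $\ell_D(\omega)\leq1/m(D)$ for all visible $D$. Define
$$\Gamma:=\sum_P\big(1-m_P\ell_{D_P}(\omega)\big)P,$$
where $P$ runs over the vertical prime divisors on $X$. This is a boundary, and $I\Gamma$ is integral.

We have $R=0$ by Proposition \ref{prop: rigidity}(1). So Lemma \ref{lem: additive} and \eqref{eq: ramification} show that, for every $\Qq$-form $\theta$ along $\Gg$,
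\begin{equation}\label{eq: compare}
\dv_X(\theta\eta)=\dv_X\theta=\dv_X(\theta\omega)+\Gamma.
\end{equation}
Taking $\theta$ to be a form gives $IK_{\Ff}\sim IK_{\Gg}\sim I(K_X+\Gamma)$, which is (1).

For (2), first let $B$ be a $\Qq$-divisor with $K_{\Ff}+B\sim_{\Qq}0$. Choose $\theta$ with $\dv_X\theta=-B$. By \eqref{eq: compare} and Lemma \ref{lem: additive},
\begin{align}
a(E,X,B+\Gamma)&=a(E,\Ff,B)&&\text{if $E$ is horizontal},\label{eq: hor}\\
a(E,X,B+\Gamma)&=a(E,\Gg,B)+m_E\ell_{D_E}(\omega)&&\text{if $E$ is vertical}.\label{eq: ver}
\end{align}
By linearity these identities also hold for $\Rr$-divisors $B$ with $K_{\Ff}+B\sim_{\Rr}0$.

Now let $B\geq0$ be such an $\Rr$-divisor, and suppose that $(X,\Ff,B)$ or $(X,B+\Gamma)$ is lc. By \eqref{eq: hor}, $(X,\Ff,B)$ is generically lc. Write $B$ as a convex combination of divisors $B_i$ as in Lemma \ref{lem: bertini}(1). By Proposition \ref{prop: rigidity}, each $B_i$ is horizontal, and both $(X,\Ff,B_i)$ and $(X,\Gg,B_i)$ are lc. By convexity the same holds for $B$. Then $(X,B+\Gamma)$ is lc by \eqref{eq: hor} and \eqref{eq: ver}. Since $\Gamma$ is vertical, it has no component in common with $B$.
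\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: complements}]
We may assume that $X$ is $\Qq$-factorial. If $(X,\Ff,B)$ is lc and $-(K_{\Ff}+B)$ is nef, then $-(K_{\Ff}+B)$ is semi-ample, because $X$ is of Fano type. In that case Lemma \ref{lem: bertini} and Proposition \ref{prop: rigidity}(1) produce an $\Rr$-complement. So in either case $(X,\Ff,B)$ has an $\Rr$-complement $B_0$.

Let $I$ and $\Gamma$ be as in Theorem \ref{thm: transfer}. Then $B_0+\Gamma$ is an $\Rr$-complement of the pair $(X,B+\Gamma)$. The divisors $B$ and $\Gamma$ have no common component, so the coefficients of $B+\Gamma$ lie in the DCC set $\Phi\cup(\frac1I\mathbb Z\cap[0,1])$. By Theorem \ref{thm: classical}, $(X,B+\Gamma)$ has an $n$-complement $\Delta^+$, where $n$ is divisible by $I$ and depends only on $d$ and $\Phi$. It may be chosen monotonic if $\overline\Phi\subset\Qq$.

Since $n\Gamma$ is integral, $B^+:=\Delta^+-\Gamma$ is effective, and $nB^+\geq n\lfloor B\rfloor+\lfloor(n+1)\{B\}\rfloor$. By Theorem \ref{thm: transfer}(1), $n(K_{\Ff}+B^+)\sim n(K_X+\Delta^+)\sim0$. By Theorem \ref{thm: transfer}(2), $(X,\Ff,B^+)$ is lc. So $B^+$ is an $n$-complement of $(X,\Ff,B)$, and it is monotonic if $\Delta^+$ is.
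\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fano}]
Let $g\colon X'\to X$ be a small $\Qq$-factorialization. Let $\Gg$ be the algebraic part of $\Ff$, and let $\Ff',\Gg'$ be the induced foliations on $X'$. The divisor $-K_{\Ff'}=-g^*K_{\Ff}$ is semi-ample. By Lemma \ref{lem: bertini} and Proposition \ref{prop: rigidity}(2), $K_{\Gg'}\equiv g^*K_{\Ff}$ and $(X',\Gg',B')$ is lc for some $B'\geq0$. In particular $\Gg'$ is lc.

By the base-point-free theorem over $X$, the divisor $K_{\Gg}$ is $\Qq$-Cartier and $K_{\Gg'}=g^*K_{\Gg}$. Thus $\Gg$ is lc and $-K_{\Gg}\equiv-K_{\Ff}$ is ample. By Theorem \ref{thm: ai fano}, $X$ is of Fano type. Now apply Theorem \ref{thm: complements} with $\Phi=\{0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: index}]
Theorem \ref{thm: complements} gives a monotonic $n$-complement $B^+$. The divisor $B^+-B$ is effective and numerically trivial, so $B^+=B$.
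\end{proof}

\section{Further remarks}

\begin{rem}[Log canonicity is necessary]
Let $w\geq3$ be odd and let $X=\mathbb P(w,w+1,w+2)$. The vector field $x_0\partial_{x_1}+x_1\partial_{x_2}$ has degree $-1$, and it is proportional to the Euler field only at the point $x_0=x_1=0$. It defines a foliation with $\Oo_X(-K_{\Ff})=\Oo_X(1)$. Then $|-nK_{\Ff}|$ is empty for $0<n<w$. So even the non-vanishing in Theorem \ref{thm: fano} fails for foliations which are not lc.
\end{rem}

\begin{rem}[Dependence on the dimension]
The integer $n$ in Theorem \ref{thm: complements} cannot be bounded in terms of the rank alone. Let $p\geq3$ be prime and let $\zeta$ be a primitive $p$-th root of unity. The vector field $\sum_i\zeta^ix_i\partial_{x_i}$ on $\mathbb P^{p-1}$ has isolated zeros. It is an eigenvector of the cyclic permutation of the coordinates, with eigenvalue of order $p$. It therefore defines a rank one foliation $\Ff$ on the quasi-\'etale quotient $\mathbb P^{p-1}/(\mathbb Z/p)$, and $K_{\Ff}$ is torsion of order $p$. This foliation is purely transcendental, hence lc by Proposition \ref{prop: rigidity}. It has an $n$-complement only when $p\mid n$.
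\end{rem}

\begin{rem}[Relative complements]
Our results are global. Proposition \ref{prop: rigidity} and Lemma \ref{lem: cotangent} both use projectivity in an essential way. We do not prove the boundedness of local or relative complements for foliations, which is known for surface germs by \cite{LMX23}. The full statement of \cite[Theorem C]{C+25} also allows $-(tK_{\Ff}+(1-t)K_X)$ to be ample for some $t\in[0,1]$. Theorem \ref{thm: fano} removes algebraic integrability only for $t=1$ and $X$ klt.
\end{rem}

\end{document}
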